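\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\Sol}{\mathrm{Sol}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Laplacians of holomorphic $\ell^p$-type]
{Laplacians of holomorphic $\ell^p$-type\\ on lattices in Sol and related groups}
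\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma=\ZZ^d\rtimes_A\ZZ$, where $A$ is hyperbolic, and let $\cL$ be the Laplacian of an arbitrary Cayley graph of $\Gamma$. We prove that $\cL$ is of holomorphic $\ell^p$-type for every $p\ne2$. In particular, its $\ell^p$-spectrum has interior points and its wave propagator grows exponentially on $\ell^p$. Thus Hebisch's differentiable functional calculus on the Lie group $\Sol$ fails on every Cayley graph of every lattice in $\Sol$. The result also holds for $\ZZ\wr\ZZ$, for nonabelian free solvable groups, and for almost every symmetric random walk on a solvable Baumslag--Solitar or lamplighter group. On lamplighter groups the type depends on the generating set.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated group and let $\mu$ be a \emph{step distribution} on $\Gamma$, that is, a symmetric probability measure whose support is finite and generates $\Gamma$. The Markov operator $P$ and the \emph{Laplacian} $\cL$ are given by
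$$
Pu(g)=\sum_{g'\in\Gamma}\mu(g')\,u(gg'),\qquad \cL=I-P .
$$
If $\mu$ is uniform on its support, then $\cL$ is the Laplacian of a Cayley graph. For $1\le p<\infty$ we write $\sigma_p(P)$ for the spectrum of $P$ on $\ell^p(\Gamma)$.

The operator $P$ is a selfadjoint contraction on $\ell^2(\Gamma)$. A continuous function $F$ on $[-1,1]$ is an \emph{$\ell^p$-multiplier} if $F(P)$ extends from finitely supported functions to a bounded operator on $\ell^p(\Gamma)$. We say that $\cL$ has a \emph{differentiable $\ell^p$-calculus} if, for some $k$, all functions of class $C^k$ are $\ell^p$-multipliers. Following \cite{LM,HLM}, we say that $\cL$ is of \emph{holomorphic $\ell^p$-type} if all $\ell^p$-multipliers extend holomorphically to a fixed disc centred at a nonisolated point of $\sigma_2(P)$.

On Lie groups, the problem of deciding between these two types has a long history, and volume growth does not decide it. Christ and M\"uller \cite{CM} found a solvable group with a sub-Laplacian of holomorphic type, and large classes of such groups were described in \cite{LM,HLM}. On the other hand, Hebisch \cite{H1,H2} established a differentiable $L^1$-calculus for the distinguished Laplacians on a class of metabelian groups of exponential growth. This class contains the unimodular group $\Sol=\RR^2\rtimes\RR$. Flow Laplacians on trees have a differentiable calculus as well \cite{HS,MSTV}.

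Much less is known for finitely generated groups. In the case of polynomial growth there is a differentiable calculus \cite{A}. In the case of subexponential growth $\sigma_p(P)$ does not depend on $p$; see \cite{BHK}, and \cite{Stu} for manifolds. For groups containing a free subsemigroup on two generators, Jenkins \cite{J} constructed selfadjoint elements of $\ell^1(\Gamma)$ with nonreal spectrum. A recent preprint of Omland \cite{O} obtains such elements for all nontrivial groups with infinite conjugacy classes. These results do not concern a prescribed element such as $\mu$. As far as we know, the type of $\cL$ has not been determined on any amenable group of exponential growth. The lattices in $\Sol$ are the first case to consider, since Hebisch's theorem suggests that they might have a differentiable calculus.

We show that they never do. Our main result, Theorem \ref{main}, implies the following statement.

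\smallskip
\emph{Let $A\in GL_d(\ZZ)$ have no eigenvalue of modulus one. For every step distribution on $\ZZ^d\rtimes_A\ZZ$ and every $p\neq2$, the Laplacian $\cL$ is of holomorphic $\ell^p$-type, $\sigma_p(P)$ contains a disc, and $\|\cos(t\sqrt{\cL})\|_{p\to p}$ grows exponentially in $|t|$.}
\smallskip

The same holds for every finitely generated amenable group which maps onto one of these groups, for instance for $\ZZ\wr\ZZ$ and for nonabelian free solvable groups. On Baumslag--Solitar groups $BS(1,q)$ and lamplighter groups $\ZZ_q\wr\ZZ$ we obtain these conclusions for the standard generators, and for almost all weights on any generating set. Here some restriction is necessary: one Cayley graph of $\ZZ_q\wr\ZZ$ has a differentiable $\ell^1$-calculus (Theorem \ref{lamp}). So neither the type of $\cL$ nor the $p$-independence of its spectrum is determined by the group. We do not treat all polycyclic groups; see Remark \ref{open}.

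The proof runs as follows. We write $\Gamma=K\rtimes\ZZ$. Each character of $K$ reduces $P$ to a difference operator on $\ZZ$, and a homoclinic character produces a localized obstacle. Two or three suitably spaced copies of this obstacle are almost transparent at a given energy, but they shift the phase of a passing wave. We attach one circle variable to each such cluster. The phase shift then becomes a Fourier multiplier on the circle, which strictly decreases the $L^p$-norm of $1+\cos x$ when $p>2$. A long row of clusters therefore carries waves whose $L^p$-norm decays in both directions, for all complex energies in a disc. To treat \emph{every} $\mu$ we must find an obstacle which does not reflect totally, and for this we use the theorem on unit equations.

Several of these ideas have precedents. The reduction to operators on $\ZZ$ is standard; see for instance \cite{GS}. Resonant transparency is the mechanism of the random dimer model \cite{DWP}. A gap between two norms is amplified along a free semigroup in \cite{J}, and holomorphic families of eigenfunctions are the basic tool of \cite{CM,LM,HLM}. The infinite products in Section \ref{scat} go back to Erd\H{o}s \cite{E}, and their zeros are studied in \cite{DFW,L}.

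Section \ref{prelim} contains the reduction to $\ZZ$ and a transference lemma. In Section \ref{scat} we study one obstacle, and in Section \ref{eigen} a row of obstacles. Section \ref{mult} gives a criterion for holomorphic type. It is applied to hyperbolic extensions in Section \ref{arith}, and to Baumslag--Solitar and lamplighter groups in Section \ref{examples}.

The letter $C$ stands for a positive constant whose value may change at each occurrence. The unit circle $\TT$ and its powers carry normalized Haar measure.

\section{Cyclic extensions of amenable groups}\label{prelim}

In this section we fix the notation and pass from $\Gamma$ to $\ZZ$. From now on $\Gamma$ is a finitely generated amenable group with a homomorphism onto $\ZZ$. Thus $\Gamma=K\rtimes_\alpha\ZZ$, with product
$$
(x,n)(y,k)=(x\,\alpha^n(y),\,n+k).
$$
The group $K$ need not be abelian. A \emph{character} is a homomorphism $\theta:K\to\TT$. We put $T\theta=\theta\circ\alpha$ and, for a step distribution $\mu$,
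$$
m_k(\theta)=\sum_{y\in K}\mu(y,k)\,\theta(y),\qquad
\pi_k=\sum_{y\in K}\mu(y,k),\qquad
a(\zeta)=\sum_k\pi_k\,\zeta^k .
$$
Then $\pi_{-k}=\pi_k$ and the support of $(\pi_k)$ generates $\ZZ$. Let $L\ge1$ be the largest element of this support.

If $u(x,n)=\theta(x)v(n)$, then $Pu(x,n)=\theta(x)\,P_\theta v(n)$, where
$$
P_\theta v(n)=\sum_{|k|\le L}m_k(T^n\theta)\,v(n+k).
$$
The symmetry of $\mu$ gives
\begin{equation}\label{sym}
m_{-k}(T^k\theta)=\overline{m_k(\theta)},
\end{equation}
so $P_\theta$ is a selfadjoint contraction on $\ell^2(\ZZ)$. The matrix of $P_{\bar\theta}$ is the complex conjugate of that of $P_\theta$. If $Sv(n)=v(n+1)$, then $P_{T^{-n}\theta}=S^{-n}P_\theta S^n$. The trivial character gives the convolution operator $a(S)$, which we denote by $P_0$.

We call a character $h$ \emph{homoclinic} if there is $c>0$ such that
\begin{equation}\label{homo}
|T^nh(y)-1|\le C_y\,e^{-2c|n|}\qquad\forall y\in K\quad\forall n\in\ZZ .
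\end{equation}
We call it \emph{admissible} for $\mu$ if it is homoclinic and nontrivial, and
$$
m_L(T^nh)\ne0\qquad\forall n\in\ZZ .
$$

We shall need the following instance of the transference principle of \cite{CW}. Let $(h_j)_{j\in\mathcal J}$ be a finite family of characters, and let $X$ be the span of finitely many monomials $w^s=\prod_jw_j^{s_j}$ on $\TT^{\mathcal J}$. We define an operator $\bP$ on $X$-valued sequences by
\begin{equation}\label{bP}
\bP(w^sv)=w^s\,P_{h^s}v,\qquad h^s=\prod_jh_j^{s_j},
\end{equation}
for scalar sequences $v$. It is a selfadjoint contraction on $\ell^2(\ZZ;X)$ when $X$ has the $L^2$-norm.

\begin{lemma}\label{transference}
Let $1<p<\infty$ and let $F$ be an $\ell^p$-multiplier. For every summable sequence $U:\ZZ\to X$,
$$
\big\|\big(F(\bP)U\big)(0)\big\|_{L^p}\le\|F(P)\|_{p\to p}\Big(\sum_n\|U(n)\|_{L^p}^p\Big)^{1/p}.
$$
\end{lemma}

\begin{proof}
We may assume that $U$ has finite support. Let $(\Phi_r)$ be a right F{\o}lner sequence in $K$. For $w\in\TT^{\mathcal J}$ put
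$$
\mathcal I_{r,w}U(x,n)=1_{\Phi_r}(x)\;U(n)\big((w_jh_j(x))_j\big).
$$
For every finite exponent $q$ we have $\int\|\mathcal I_{r,w}U\|_q^q\,dw=|\Phi_r|\sum_n\|U(n)\|_{L^q}^q$. Without the factor $1_{\Phi_r}$ this map would intertwine $\bP$ and $P$. So for a polynomial $F$ the function $F(P)\mathcal I_{r,w}U-\mathcal I_{r,w}F(\bP)U$ is uniformly bounded and is supported in $o(|\Phi_r|)$ points. Hence
$$
\frac1{|\Phi_r|}\int\big\|F(P)\mathcal I_{r,w}U-\mathcal I_{r,w}F(\bP)U\big\|_2^2\,dw\longrightarrow0 .
$$
By uniform approximation this holds for all continuous $F$. Let $W$ be a bounded function on $\TT^{\mathcal J}$, regarded as a sequence supported at $n=0$. Then
$$
\int\big(F(\bP)U\big)(0)\,\overline W\,dw
=\lim_{r\to\infty}\frac1{|\Phi_r|}\int\big\langle F(P)\mathcal I_{r,w}U,\mathcal I_{r,w}W\big\rangle\,dw ,
$$
and H\"older's inequality completes the proof.
\end{proof}

Taking $p=2$ and $X=\CC$, we see that $F(P)=0$ implies $F(P_0)=0$. Therefore $\sigma_2(P)$ contains the interval $a(\TT)$, whose right endpoint is $1$.

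\section{Scattering by a homoclinic character}\label{scat}

Let $h$ be homoclinic. We study the equation $P_hv=a(\zeta)v$, mainly for $\zeta$ near $1$. Since $a(w)$ is a polynomial in $w+w^{-1}$, we may write
$$
a(w)-a(\zeta)=(w+w^{-1}-\zeta-\zeta^{-1})\,B_\zeta(w)
$$
with a Laurent polynomial $B_\zeta$. On $\TT$ the function $a-1$ vanishes only at $1$, and $B_1(1)=\frac12\sum k^2\pi_k>0$. So $B_1$ has no zero on $\TT$. Writing $B_\zeta$ also for the operator $B_\zeta(S)$, we get
$$
P_0-a(\zeta)=B_\zeta\Delta_\zeta,\qquad \Delta_\zeta=S+S^{-1}-\zeta-\zeta^{-1}.
$$
We decrease $c$ in \eqref{homo} and choose a disc $\cD$ centred at $1$ so that, for $\zeta\in\cD$, the operator $B_\zeta^{-1}$ is convolution with a kernel which is $O(e^{-2c|n|})$. We also require that $|\zeta|^{\pm1}\le e^{c/8}$ on $\cD$, and that $a'(\zeta)\ne0$ and $\zeta^2\neq1$ on $\cD\setminus\{1\}$.

Let $\cE$ be the Banach space of sequences which are $O(e^{c|n|/4})$. For $v\in\cE$, the equation $P_hv=a(\zeta)v$ is equivalent to $\Delta_\zeta v=Q_\zeta v$, where
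\begin{equation}\label{Q}
Q_\zeta=-B_\zeta^{-1}(P_h-P_0),\qquad |Q_\zeta(n,n')|\le Ce^{-c(|n|+|n'|)} .
\end{equation}
The kernel $\cN_\zeta$ of $\Delta_\zeta$ has dimension two, and we call its elements \emph{free waves}. Put $s_\zeta(n)=(\zeta^n-\zeta^{-n})/(\zeta-\zeta^{-1})$, which is holomorphic in $\cD$, and
$$
G_\zeta\rho(n)=\sum_{n'<n}s_\zeta(n-n')\rho(n'),\qquad
\Sigma_\zeta\rho(n)=\sum_{n'\in\ZZ}s_\zeta(n-n')\rho(n').
$$
Then $\Delta_\zeta G_\zeta\rho=\rho$ and $\Sigma_\zeta\rho\in\cN_\zeta$. By \eqref{Q}, $G_\zeta Q_\zeta$ is a holomorphic family of compact operators on $\cE$. Suppose that $u\in\cN_\zeta$ and that $v\in\cE$ satisfies $v=u+G_\zeta Q_\zeta v$. Then $P_hv=a(\zeta)v$, and
\begin{equation}\label{asym}
v(n)=O(e^{-c|n|})+\begin{cases}u(n)&\text{if }n\le0,\\ (u+\Sigma_\zeta Q_\zeta v)(n)&\text{if }n\ge0.\end{cases}
\end{equation}
We say that $\zeta$ is \emph{regular} for $h$ if $I-G_\zeta Q_\zeta$ is invertible on $\cE$. In that case we put
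$$
\Omega_\zeta=(I-G_\zeta Q_\zeta)^{-1},\qquad
g_\zeta=I+\Sigma_\zeta Q_\zeta\Omega_\zeta:\ \cN_\zeta\to\cN_\zeta .
$$
The \emph{transfer matrix} $g_\zeta$ sends the free wave at $-\infty$ to the free wave at $+\infty$.

If $v$ and $v'$ solve $P_hv=Ev$ with $E$ real, then the flux
$$
\mathcal W_n(v,v')=\sum_{j<n\le l}\Big(P_h(j,l)\,v(l)\,\overline{v'(j)}-P_h(l,j)\,v(j)\,\overline{v'(l)}\Big)
$$
does not depend on $n$, because $P_h$ is Hermitian. Suppose that $\zeta+\zeta^{-1}$ is real and $\zeta\ne1$. The flux of two free waves $u,u'$ with respect to $P_0$ equals $\omega(u,\overline{u'})$, where $\omega$ is the alternating bilinear form on $\cN_\zeta$ with
\begin{equation}\label{omega}
\omega(\zeta^n,\zeta^{-n})=\sum_{k>0}k\pi_k(\zeta^k-\zeta^{-k})=\zeta a'(\zeta)\ne0 .
\end{equation}

A homoclinic character may have no regular point at all. To exclude this we follow the transmission coefficient along the real axis down to $\zeta=0$, where it can be computed. Put
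$$
\Pi(h)=\prod_{j\in\ZZ}\frac{m_{-L}(T^{jL}h)}{\pi_L}.
$$
The product converges absolutely by \eqref{homo}.

\begin{lemma}\label{transmission}
Let $h$ be homoclinic. For $0<\zeta<1$ the equation $P_h\psi=a(\zeta)\psi$ has a solution $\psi(n)=\zeta^n\phi(n)$ such that $\phi$ tends to $1$ at $-\infty$ and to a number $t_h(\zeta)$ at $+\infty$. The function $t_h$ is real analytic on $(0,1)$, and
$$
\lim_{\zeta\to0}t_h(\zeta)=\frac1L\sum_{r=0}^{L-1}\Pi(T^rh).
$$
\end{lemma}

\begin{proof}
The equation for $\phi$ is $\widetilde P_h\phi=\phi$, where
$$
\widetilde P_h\phi(n)=\sum_k\frac{\zeta^k}{a(\zeta)}\,m_k(T^nh)\,\phi(n+k).
$$
The corresponding operator $\widetilde P_0$ for the trivial character belongs to the random walk with step law $\tilde\pi_k=\zeta^k\pi_k/a(\zeta)$. Its mean is $-d$, where $d=-\zeta a'(\zeta)/a(\zeta)>0$. Let $\gamma(n)=\sum_{j\ge0}\tilde\pi^{*j}(-n)$ be its Green function. For $1<|w|<1/\zeta$,
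\begin{equation}\label{green}
\sum_n\gamma(n)\,w^{-n}=\frac{a(\zeta)}{a(\zeta)-a(\zeta w)} .
\end{equation}
The only pole of the right-hand side on $\TT$ is $w=1$, with principal part $1/(d(w-1))$. After this part is subtracted, the remainder is holomorphic for $w$ in an annulus around $\TT$ and for $\zeta$ in a complex neighbourhood of the given point. Thus $\gamma-d^{-1}1_{\{n>0\}}$ decays exponentially, and $\gamma\in\ell^\infty$ depends analytically on $\zeta$.

Put $\widetilde V=\widetilde P_h-\widetilde P_0$. Then $|\widetilde V\phi(n)|\le Ce^{-c|n|}\|\phi\|_\infty$, uniformly in $\zeta\in(0,1)$. For a constant $\epsilon$ we consider in $\ell^\infty$ the Fredholm equation
$$
\phi=\epsilon+\gamma*\widetilde V\phi .
$$
Every solution tends to $\epsilon$ at $-\infty$ and satisfies $\widetilde P_h\phi=\phi$. Hence $|\phi|\le\widetilde P_0^{\,j}|\phi|$ for all $j$. Since the walk drifts to $-\infty$, we get $|\phi|\le|\epsilon|$. So the homogeneous equation has only the zero solution. The equation with $\epsilon=1$ therefore has a unique solution $\phi$, which is analytic in $\zeta$ and bounded by $1$. Its limit at $+\infty$ is
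$$
t_h(\zeta)=1+d^{-1}\sum_n\widetilde V\phi(n).
$$

Now let $\zeta\to0$. Then $\tilde\pi$ tends to the point mass at $-L$, and $d\to L$. From \eqref{green} with $w=2$ and the inequality $\gamma\le\gamma(0)$ we get $\gamma(n)\le C\min(1,2^n)$ for small $\zeta$. Hence $\phi(n)\to1$ as $n\to-\infty$, uniformly for small $\zeta$. So every pointwise limit point $\phi_0$ of the functions $\phi$ tends to $1$ at $-\infty$, and it satisfies $\phi_0(n)=\pi_L^{-1}m_{-L}(T^nh)\,\phi_0(n-L)$. It follows that $\phi$ converges pointwise to
$$
\phi_0(n)=\prod_{j\ge0}\frac{m_{-L}(T^{n-jL}h)}{\pi_L}.
$$
Since $\widetilde V\phi=\phi-\widetilde P_0\phi$, dominated convergence gives
$$
\sum_n\widetilde V\phi(n)\longrightarrow\sum_n\big(\phi_0(n)-\phi_0(n-L)\big)=\sum_{r=0}^{L-1}\big(\Pi(T^rh)-1\big).
$$
This proves the formula for the limit.
\end{proof}

For $\zeta=e^{i\kappa}\in\cD\setminus\{1\}$ with $\kappa$ real, we put $e_\pm(n)=e^{\pm i\kappa n}$ and write operators on $\cN_\zeta$ as matrices in the real basis $\cos\kappa n$, $\sin\kappa n$. The operators $R_\vartheta$ given by $R_\vartheta e_\pm=e^{\pm i\vartheta}e_\pm$ form the group $SO(2)$, and $S$ acts on $\cN_\zeta$ as $R_\kappa$.

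\begin{proposition}\label{obstacle}
Suppose that $\mu$ has an admissible character. Then there are a homoclinic character $h$ and $\kappa_0>0$ with the following property. For $0<\kappa<\kappa_0$ the point $e^{i\kappa}$ is regular for $h$ and for $\bar h$, and their transfer matrices have the form $e^{i\beta}g$ and $e^{-i\beta}g$, where
$$
\beta\in\RR,\qquad g\in SL_2(\RR)\setminus SO(2).
$$
\end{proposition}

\begin{proof}
\emph{Choice of $h$.} Let $h_0$ be admissible. By \eqref{sym} the numbers $\Pi(T^rh_0)$, $0\le r<L$, are nonzero. Hence $\sum_r\Pi(T^rh_0)^k\ne0$ for some $k\in\{1,\dots,L\}$. Put
$$
h=\prod_{j=0}^{k-1}T^{jLM}h_0
$$
and let $M\to\infty$. By \eqref{homo}, $h$ tends pointwise to $h_0$, and $\Pi(T^rh)$ tends to $\Pi(T^rh_0)^k$. We fix $M$ so large that $h$ is nontrivial and $\sum_r\Pi(T^rh)\neq0$. By Lemma \ref{transmission} there is $\zeta\in\cD\cap(0,1)$ with $t_h(\zeta)\ne0$.

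\emph{Regularity.} We claim that this $\zeta$ is regular. Let $v=G_\zeta Q_\zeta v$. By \eqref{asym}, $v(n)=O(e^{-c|n|})$ at $-\infty$ and $v(n)=c_1\zeta^n+c_2\zeta^{-n}+O(e^{-cn})$ at $+\infty$. Let $\psi$ be as in Lemma \ref{transmission}. The flux $\mathcal W_n(v,\psi)$ tends to $0$ at $-\infty$ and to $-c_2\,\overline{t_h(\zeta)}\,\zeta a'(\zeta)$ at $+\infty$. Thus $c_2=0$ and $v\in\ell^2$. Since $a(\zeta)>1\ge\|P_h\|$, we get $v=0$, and the claim follows from the Fredholm alternative.

By the analytic Fredholm theorem \cite{Ste}, $\Omega_\zeta$ is meromorphic in $\cD$. So all $\zeta$ in a punctured neighbourhood of $1$ are regular.

\emph{Reflection.} Write $g_\zeta(\zeta^n)=t(\zeta)\zeta^n+r(\zeta)\zeta^{-n}$. The functions $t$ and $r$ are meromorphic in $\cD$. Suppose that $r\equiv0$. Let $k\ge0$ be the order of the pole of $v_\zeta=\Omega_\zeta(\zeta^n)$ at $1$, and put $v=\lim_{\zeta\to1}(\zeta-1)^kv_\zeta$. Then $v=\epsilon+G_1Q_1v$, where $\epsilon=1$ if $k=0$ and $\epsilon=0$ otherwise. In both cases $v\ne0$. Moreover, the sequence
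$$
\epsilon+\Sigma_1Q_1v=\lim_{\zeta\to1}(\zeta-1)^k\,t(\zeta)\,\zeta^n
$$
is constant. By \eqref{asym}, $v$ is a bounded solution of $P_hv=v$.

Now $|v|\le P_0|v|$, and the walk $P_0$ is irreducible and recurrent. Hence $|v|$ is constant. The function $u(x,n)=h(x)v(n)$ has constant modulus and satisfies $Pu=u$. So $u$ takes the same value at neighbouring points, and it is constant on $\Gamma$. This is impossible, because $h$ is nontrivial. Therefore $r\not\equiv0$, and $r$ has no zero in a punctured neighbourhood of $1$.

\emph{Form of the matrices.} Let $\zeta=e^{i\kappa}$ with $\kappa>0$ small. The operators $B_\zeta$, $G_\zeta$ and $\Sigma_\zeta$ are real. So $\zeta$ is regular for $\bar h$, with transfer matrix $\overline{g_\zeta}$. Conservation of the flux gives $\omega(g_\zeta u,\overline{g_\zeta}u')=\omega(u,u')$ for all free waves $u,u'$. We also have $\omega(g_\zeta u,g_\zeta u')=\det g_\zeta\cdot\omega(u,u')$. By \eqref{omega}, $g_\zeta$ is invertible and $\overline{g_\zeta}=(\det g_\zeta)^{-1}g_\zeta$. Hence $\det g_\zeta=e^{2i\beta}$ with $\beta$ real, and $g=e^{-i\beta}g_\zeta$ belongs to $SL_2(\RR)$. It is not a rotation, since $r(\zeta)\ne0$.
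\end{proof}

Translating an obstacle conjugates its transfer matrix by a rotation. The next lemma therefore produces transparent clusters. The angle $y$ in its proof is the Thomas--Wigner angle of a product of two boosts.

\begin{lemma}\label{rotation}
Let $g\in SL_2(\RR)\setminus SO(2)$. There are $b\in\{2,3\}$, angles $\vartheta_1,\dots,\vartheta_b$ and $\vartheta\notin\pi\ZZ$ such that
$$
(R_{-\vartheta_b}\,g\,R_{\vartheta_b})\cdots(R_{-\vartheta_1}\,g\,R_{\vartheta_1})=R_\vartheta .
$$
\end{lemma}

\begin{proof}
Write $g=R_xH$ with $H\ne I$ positive definite. Let $\mathcal H$ be the set of conjugates of $H$ by rotations. It consists of all positive definite matrices in $SL_2(\RR)$ of norm $\|H\|$, so it is connected and closed under inversion. The products of $b$ conjugates of $g$ by rotations are exactly the matrices $R_{bx}H_1\cdots H_b$ with $H_l\in\mathcal H$. For $b=2$ we thus obtain $R_{2x}$.

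The function $H'\mapsto\|HH'\|$ takes the values $1$ and $\|H\|^2$ on $\mathcal H$. Choose $H'\in\mathcal H$ with $\|HH'\|=\|H\|$. Then $HH'=R_yH''$ with $H''\in\mathcal H$, and for $b=3$ we obtain $R_{3x+y}$. Since $\cos y\cdot\tr H''=\tr(HH')>0$, we have $\cos y\ne0$. If $\sin y=0$, then $HH'$ is symmetric, so $H$ and $H'$ commute and $H'=H^{\pm1}$. This contradicts the choice of $H'$. Hence $y\notin\frac\pi2\ZZ$, and $2x$ and $3x+y$ cannot both lie in $\pi\ZZ$.
\end{proof}

\section{A holomorphic family of eigenfunctions}\label{eigen}

In this section $h$ and $\kappa_0$ are as in Proposition \ref{obstacle}. We fix $p\in(2,\infty)$ and $\kappa\in(0,\kappa_0)\setminus\pi\QQ$, put $\zeta=e^{i\kappa}$ and $E=a(\zeta)$, and drop the subscript $\zeta$. We take $b$, $\vartheta_l$ and $\vartheta$ from Lemma \ref{rotation}. The construction involves two integers $D$ and $M$. Until $D$ is fixed in Proposition \ref{cauchy}, the constants $C$ depend on neither of them.

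Let $Y$ be the span of the functions $1,w,\bar w$ on $\TT$. Let $\cT_\pm$ be the operator on $Y$ which fixes $1$ and multiplies both $w$ and $\bar w$ by $e^{\pm i\vartheta}$. Let $f$ be the positive multiple of $1+\operatorname{Re}w$ with $\|f\|_{L^p}=1$.

\begin{lemma}\label{gain}
There is $\delta\in(0,1)$ such that $\|\cT_+f\|_{L^p}=\|\cT_-f\|_{L^p}=\delta^2$.
\end{lemma}

\begin{proof}
We have $|1+e^{\pm i\vartheta}\cos x|^p=(1+\cos^2x+2\cos\vartheta\cos x)^{p/2}$. Since $p>2$, the mean over $x$ is an even, strictly convex function of $\cos\vartheta\in[-1,1]$. It is therefore smaller at $|\cos\vartheta|<1$ than at $\cos\vartheta=1$.
\end{proof}

We give $Y$ the second norm
$$
\|u\|_*=\max\big\{\|u\|_{L^p},\ \delta^{-2}\|\cT_+u\|_{L^p},\ \delta^{-2}\|\cT_-u\|_{L^p}\big\}.
$$
Rotations of $\TT$ are isometries for both norms. The projections onto $1$, $w$ and $\bar w$ are averages of rotations with unimodular weights, so they are contractions. In particular $\|u\|_*\le3\delta^{-2}\|u\|_{L^p}$. Also $\|f\|_*=1$.

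Let $X$ be the tensor product of $2M$ copies of $Y$, in the variables $w_j$, $-M\le j<M$. Put $\mathbf f=\prod_jf(w_j)$. For $j\in\ZZ$, let $\|\cdot\|_{(j)}$ be the following projective tensor norm on $X$: the factor with index $j'$ has the $L^p$-norm if $0\le j'<j$ or $j\le j'<0$, and it has the norm $\|\cdot\|_*$ otherwise. We set
$$
|u|_j=\delta^{-\nu(j)}\|u\|_{(j)},\qquad \nu(j)=\min\big(|j|,\,2M-|j|\big).
$$
Since the $L^p$-norm is multiplicative on elementary tensors, these definitions give
\begin{equation}\label{norms}
\|u\|_{L^p}\le\delta^{\nu(j)}|u|_j,\qquad |u|_{j\pm1}\le3\delta^{-3}|u|_j,\qquad|\mathbf f|_0=1 .
\end{equation}
Let $\cT_\pm^{(j)}$ denote $\cT_\pm$ acting in the variable $w_j$, or the identity if there is no such variable. Then
\begin{equation}\label{contract}
|\cT^{(j)}_\pm u|_{j+1}\le\delta\,|u|_j\quad(j\ge0),\qquad
|\cT^{(j)}_\pm u|_{j}\le\delta\,|u|_{j+1}\quad(j<0).
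\end{equation}
For each of the norms $|\cdot|_j$, and for the $L^p$-norm, rotations of one variable are isometries and the three projections in one variable are contractions.

We divide $\ZZ$ into \emph{cells} $I_r=[rD,(r+1)D)$ and into \emph{blocks} $J_j=[jN,(j+1)N)$, where $N=bD$. Let $-M\le j<M$ and let $I_r$ be the $l$-th cell of $J_j$. Since $\kappa/\pi$ is irrational, there is an integer $n_r$ in the middle third of $I_r$ such that
$$
|e^{i\kappa n_r}-e^{i\vartheta_l}|\le\varepsilon_D ,
$$
where $\varepsilon_D$ does not depend on $r$ or $M$ and tends to $0$ as $D\to\infty$. The other cells contain no point $n_r$. We put
$$
h_j=\prod_{I_r\subset J_j}T^{-n_r}h\qquad(-M\le j<M)
$$
and define $\bP$ by \eqref{bP}.

Let $\cB$ be the Banach space of sequences $v:\ZZ\to X$ with
$$
\|v\|=\sup_{j\in\ZZ}\ \sup_{n\in J_j}|v(n)|_j<\infty .
$$
By \eqref{norms}, for all large $D$ we have
\begin{equation}\label{growth}
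|v(n)|_j\le Ce^{c\dist(n,J_j)/4}\,\|v\|\qquad\forall n,j\in\ZZ .
\end{equation}

\begin{proposition}\label{cauchy}
There are $D$ and $C_1$ such that the following holds for every $M$. For all $\rho\in\cB$ and $x_0,x_{-1}\in X$, the problem
$$
(\bP-E)v=\rho,\qquad v(0)=x_0,\quad v(-1)=x_{-1}
$$
has a unique solution $v\in\cB$, and $\|v\|\le C_1\big(\|\rho\|+|x_0|_0+|x_{-1}|_0\big)$.
\end{proposition}

\begin{proof}
The matrix of $\bP$ is
$$
\bP(n,n+k)=\sum_y\mu(y,k)\prod_r\tau_r(n,y),
$$
where, for $I_r\subset J_j$, the operator $\tau_r(n,y)$ rotates $w_j$ by $T^{n-n_r}h(y)$. It is an isometry, and $\|\tau_r(n,y)-I\|\le Ce^{-2c|n-n_r|}$. Let $\bP_r$ be obtained by keeping only the factor $\tau_r$. If $I_r$ contains no point $n_r$, let $\bP_r=P_0$. Put $\bQ=-B^{-1}(\bP-P_0)$ and $\bQ_r=-B^{-1}(\bP_r-P_0)$. As in \eqref{Q},
\begin{equation}\label{kernels}
\begin{aligned}
\|\bQ_r(n,n')\|&\le Ce^{-c(|n-n_r|+|n'-n_r|)},\\
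\|(\bQ-\bQ_r)(n,n')\|&\le C\sum_{r'\ne r}e^{-c(|n-n_{r'}|+|n'-n_{r'}|)} .
\end{aligned}
\end{equation}
These bounds hold for each of the norms $|\cdot|_j$ and for the $L^p$-norm. For $v\in\cB$, the equation $(\bP-E)v=\rho$ is equivalent to
$$
\Delta v=\bQ v+B^{-1}\rho .
$$
We first take a solution $v\in\cB$ and prove the estimate. Put
$$
\eta=e^{-cD/4}\|v\|+D\|\rho\| .
$$
Let $u_r$ be the $X$-valued free wave which agrees with $v$ at $rD-1$ and at $rD$. We measure free waves by $|c_+e_++c_-e_-|_j=|c_+|_j+|c_-|_j$.

\emph{Step 1: one cell.} Let $I_r\subset J_j$. Let $\tilde v$ be equal to $v$ on $I_r$, to $u_r$ on the left of $I_r$, and to $u_{r+1}$ on the right of $I_r$. Then $|\tilde v(n)|_j\le C\|v\|$ for all $n$. Moreover $\Delta\tilde v=1_{I_r}\Delta v=\bQ_r\tilde v+\sigma$, where
$$
\sigma=1_{I_r}\big[(\bQ-\bQ_r)v+\bQ_r(v-\tilde v)+B^{-1}\rho\big]-1_{\ZZ\setminus I_r}\bQ_r\tilde v .
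$$
The point $n_r$ has distance at least $D/3$ from $\ZZ\setminus I_r$. For $r'\ne r$, the point $n_{r'}$ has distance at least $|r-r'|D/3$ from $I_r$. So \eqref{growth} and \eqref{kernels} give
$$
\sum_n|\sigma(n)|_j\le C\eta .
$$
Since $\Delta\tilde v$ has finite support,
\begin{equation}\label{volterra}
\tilde v=u_r+G(\bQ_r\tilde v+\sigma),\qquad u_{r+1}=u_r+\Sigma(\bQ_r\tilde v+\sigma).
\end{equation}

The kernels of $G$ and $\Sigma$ are bounded. The identity $\Omega=I+GQ\Omega$ shows that $\Omega$ is bounded on $\ell^\infty$. The identity $\Omega=I+\Omega GQ$ then shows that $\Omega-I$ has a matrix which is $O(e^{-c|n'|})$, uniformly in $n$. So $\Omega$ acts boundedly on bounded sequences with values in any normed space, and the same holds for $\bar h$.

Suppose that $I_r$ contains a point $n_r$. On the monomials of degree $s\in\{0,\pm1\}$ in $w_j$, the operator $\bP_r$ acts as $S^{-n_r}P_{h^s}S^{n_r}$. We apply the three projections in $w_j$ to \eqref{volterra} and solve the first equation for $\tilde v$. This gives
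\begin{equation}\label{cell}
\sup_{n\in I_r}|v(n)|_j\le C\big(|u_r|_j+\eta\big),\qquad |u_{r+1}-\mathbf g_ru_r|_j\le C\eta ,
\end{equation}
where $\mathbf g_r$ is the identity in degree $s=0$ and is $e^{is\beta}R_{-\kappa n_r}\,g\,R_{\kappa n_r}$ in degrees $s=\pm1$. For the remaining cells $\bQ_r=0$, and \eqref{cell} holds with $\mathbf g_r=I$.

\emph{Step 2: one block.} Let $\mathbf G_j$ be the product of the $\mathbf g_r$ over the cells of $J_j$, with the first cell on the right. If $-M\le j<M$, then by Lemma \ref{rotation} it acts in degrees $s=\pm1$ as $e^{ibs\beta}(R_\vartheta+O(\varepsilon_D))$. The factor $e^{ibs\beta}$ is a rotation of $w_j$. So, for every $j$, up to an isometry and an error of norm $O(\varepsilon_D)$, the operator $\mathbf G_j$ is
$$
c_+e_++c_-e_-\longmapsto(\cT_+^{(j)}c_+)\,e_++(\cT_-^{(j)}c_-)\,e_- .
$$
The same holds for $\mathbf G_j^{-1}$, with $\cT_+$ and $\cT_-$ interchanged.

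Put $A_j=|u_{jb}|_j$ and $\delta_1=(1+\delta)/2$. For large $D$, the inequalities \eqref{norms}, \eqref{contract} and \eqref{cell} yield
$$
A_{j+1}\le\delta_1A_j+C\eta\quad(j\ge0),\qquad A_j\le\delta_1A_{j+1}+C\eta\quad(j<0).
$$
Hence $A_j\le A_0+C\eta$ for all $j$. Using \eqref{cell} once more, we get
$$
\|v\|\le C\big(|x_0|_0+|x_{-1}|_0+e^{-cD/4}\|v\|+D\|\rho\|\big).
$$
We now fix $D$ so large that $Ce^{-cD/4}\le1/2$. This proves the estimate, and with it uniqueness.

\emph{Step 3: existence.} For fixed $M$, the space $X$ has finite dimension and the norm of $\cB$ is equivalent to $\sup_n\delta^{|n|/N}\|v(n)\|_{L^p}$. Let $G^0\rho$ be the solution of $\Delta v=\rho$ which vanishes at $0$ and $-1$. Then $\|G^0\rho(n)\|_{L^p}\le C\sum_{|n'|\le|n|}\|\rho(n')\|_{L^p}$, so $G^0$ is bounded on $\cB$. The operator $B^{-1}$ is bounded on $\cB$ too, and $\bQ$ is compact by \eqref{kernels}.

Our problem is equivalent to $(I-G^0\bQ)v=u_0+G^0B^{-1}\rho$, where $u_0$ is the free wave with the given data. The operator $I-G^0\bQ$ is injective by Step 2, and so it is invertible.
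\end{proof}

From now on constants may depend on $D$, but still not on $M$.

\begin{corollary}\label{family}
For $|z-E|<1/(2C_1)$ there are sequences $v_z\in\cB$, depending holomorphically on $z$, such that
$$
\bP v_z=z\,v_z,\qquad v_z(0)=\mathbf f,\qquad\|v_z\|\le2C_1 .
$$
\end{corollary}

\begin{proof}
Let $v_E$ be the solution with $\rho=0$, $x_0=\mathbf f$ and $x_{-1}=0$. Let $\mathbf R\rho$ be the solution with right-hand side $\rho$ and zero data. We take $v_z=\sum_{l\ge0}(z-E)^l\,\mathbf R^lv_E$.
\end{proof}

\section{Multipliers and growth of the wave propagator}\label{mult}

We can now prove the criterion for holomorphic type.

\begin{theorem}\label{criterion}
Let $\Gamma=K\rtimes\ZZ$ be finitely generated and amenable, and let $\mu$ be a step distribution which has an admissible character. Then there is $\kappa_0>0$ with the following property. For every $p\in[1,\infty)\setminus\{2\}$ and every $\kappa\in(0,\kappa_0)\setminus\pi\QQ$ there is an open disc $\mathcal U$, centred at $E=a(e^{i\kappa})$, such that every $\ell^p$-multiplier agrees on $\mathcal U\cap\RR$ with a function holomorphic in $\mathcal U$.

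In particular, $\cL$ is of holomorphic $\ell^p$-type for every $p\ne2$.
\end{theorem}

\begin{proof}
Let $F$ be an $\ell^p$-multiplier. The matrix of $F(P)$ is symmetric. By duality and interpolation we may therefore assume that $2<p<\infty$, and we use the notation of Section \ref{eigen}.

We choose $\mathcal U$ so small that, on the concentric disc of twice the radius, Corollary \ref{family} applies and $a$ has a holomorphic inverse $z\mapsto\zeta(z)$ with $\zeta(E)=e^{i\kappa}$. We may assume that the values of this inverse lie in a compact subset of $\cD\setminus\{1\}$. For real $z$ we have $|\zeta(z)|=1$. The disc $\mathcal U$ depends neither on $M$ nor on $F$.

Let $\varphi\in C_c^\infty(\mathcal U\cap\RR)$, and form the wave packet
$$
U(n)=\int\varphi(x)\,v_x(n)\,dx .
$$
We claim that
\begin{equation}\label{tail}
\sum_{|n|>MN}\|U(n)\|_{L^p}\le C_\varphi\,\delta^M .
\end{equation}
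By \eqref{norms} and \eqref{growth}, $\|v_z(n)\|_{L^p}\le C\delta^Me^{c|n-MN|/4}$ for all $n$. Put $\sigma_z=\Delta_{\zeta(z)}v_z=-B_{\zeta(z)}^{-1}(\bP-P_0)v_z$. The bounds \eqref{kernels} hold uniformly for $\zeta\in\cD$, and all points $n_r$ lie on the left of $MN$. Hence $\|\sigma_z(n)\|_{L^p}\le C\delta^Me^{-c(n-MN)}$ for $n\ge MN$. For these $n$, with $\zeta=\zeta(z)$, we can write
$$
v_z(n)=c_+(z)\,\zeta^{n-MN}+c_-(z)\,\zeta^{MN-n}-\sum_{n'\ge n}s_\zeta(n-n')\,\sigma_z(n').
$$
The last sum is holomorphic in $z$ and is $O(\delta^Me^{-c(n-MN)})$. Taking $n=MN$ and $n=MN+1$, we see that $c_\pm$ are holomorphic and $O(\delta^M)$ in $L^p$. By Cauchy's estimates the same bound holds for their first two derivatives on $\mathcal U$. Two integrations by parts in $x$ now give
$$
\|U(n)\|_{L^p}\le C_\varphi\,\delta^M(n-MN)^{-2}\qquad\forall n>MN .
$$
The range $n<-MN$ is treated in the same way, and \eqref{tail} follows.

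In particular $U$ is summable. Since $\bP^lU=\int x^l\varphi(x)v_x\,dx$ and $v_x(0)=\mathbf f$, we have
\begin{equation}\label{packet}
\big(F(\bP)U\big)(0)=\Big(\int F\varphi\,dx\Big)\,\mathbf f
\end{equation}
for polynomials $F$. By uniform approximation, \eqref{packet} holds for all continuous $F$.

The functional $\Lambda(u)=\int u\,\mathbf f^{\,p-1}dw$ has norm one on $L^p$, and $\Lambda(\mathbf f)=1$. Put
$$
F_M(z)=\Lambda\Big(\big(F(\bP)(1_{[-MN,MN]}\,v_z)\big)(0)\Big).
$$
This function is holomorphic in $\mathcal U$. By \eqref{norms}, $\sum_{|n|\le MN}\|v_z(n)\|_{L^p}\le C$. So Lemma \ref{transference} gives $|F_M|\le C\|F(P)\|_{p\to p}$ on $\mathcal U$, uniformly in $M$. The same lemma, together with \eqref{tail} and \eqref{packet}, gives
$$
\Big|\int(F-F_M)\,\varphi\,dx\Big|\le C_\varphi\,\delta^M\,\|F(P)\|_{p\to p}.
$$
By Montel's theorem a subsequence of $(F_M)$ converges locally uniformly in $\mathcal U$. Its limit is holomorphic and agrees with $F$ on $\mathcal U\cap\RR$.

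Finally, $E$ is not isolated in $\sigma_2(P)$, because $a(\TT)\subset\sigma_2(P)$.
\end{proof}

\begin{corollary}\label{wave}
Under the hypotheses of Theorem \ref{criterion}, let $p\in[1,\infty)\setminus\{2\}$.
\begin{itemize}
\item[(i)] Each of the discs $\mathcal U$ is contained in $\sigma_p(P)$.
\item[(ii)] There is $\varepsilon>0$ such that, for all $t\in\RR$,
$$
\|\cos(t\sqrt{\cL})\|_{p\to p}\ge\sinh(\varepsilon|t|),\qquad\|e^{it\cL}\|_{p\to p}\ge e^{\varepsilon|t|}.
$$
\item[(iii)] Let $\psi\in C_c([0,\infty))$ be nonzero. For all small $\tau>0$ outside a countable set, $\psi(\cL/\tau)$ is unbounded on $\ell^p$. This applies to smooth cutoffs and to Riesz means of every positive order.
\end{itemize}
\end{corollary}

\begin{proof}
For (i) we may assume by duality that $p<2$. Let $z\in\mathcal U\setminus\RR$ and suppose that $P-z$ is invertible on $\ell^p$. Since $\ell^p\subset\ell^2$, its inverse is the restriction of the $\ell^2$-resolvent. So $x\mapsto(x-z)^{-1}$ is an $\ell^p$-multiplier, contrary to Theorem \ref{criterion}. As $\sigma_p(P)$ is closed, (i) follows.

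By (i) and the spectral mapping theorem, $\|F(P)\|_{p\to p}\ge\sup_{\mathcal U}|F|$ for entire $F$. This gives (ii).

Let $x_0>0$ be the right endpoint of the support of $\psi$. The function $x\mapsto\psi((1-x)/\tau)$ is not analytic at $1-\tau x_0$. For all small $\tau$ outside a countable set, this point is one of the centres $E$. This gives (iii).
\end{proof}

\section{Admissible characters of hyperbolic extensions}\label{arith}

In this section we show that, on a large class of groups, every step distribution has an admissible character.

Let $\lambda\ne0$ be an algebraic number of degree $d$ with no Galois conjugate on $\TT$. Let $R=\ZZ[\lambda,\lambda^{-1}]$, and let $\Phi(x)=\sum_{k=0}^d\Phi_kx^k$ be the primitive minimal polynomial of $\lambda$ over $\ZZ$. The numbers
$$
\xi_n=\int_\TT\frac{w^n}{\Phi(w)}\,dw
$$
are real and decay exponentially as $|n|\to\infty$. The sum $\sum_k\Phi_k\xi_{n+k}$ equals $1$ for $n=0$ and $0$ otherwise. By Gauss's lemma, $R=\ZZ[x,x^{-1}]/(\Phi)$. So there is a character $\chi$ of the additive group of $R$ with
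\begin{equation}\label{chi}
\chi(\lambda^n)=e^{2\pi i\xi_n}\qquad\forall n\in\ZZ .
\end{equation}
This is the fundamental homoclinic point of Lind and Schmidt \cite{LS}.

\begin{lemma}\label{hyperplane}
Suppose in addition that $\lambda$ has conjugates both inside and outside $\TT$. Let $y\in R\setminus\{0\}$ and $w\in\TT$. Then the set $\{x\in R:\chi(xy)=w\}$ lies in an affine hyperplane of the $\QQ$-vector space $\QQ(\lambda)$.
\end{lemma}

\begin{proof}
Suppose first that all $\xi_n$ are rational. Then $(\xi_n)_{n\ge1}$ is a rational solution of the linear recurrence defined by $\Phi$. So there is $x\in\QQ(\lambda)$ such that $\xi_n=\operatorname{Tr}_{\QQ(\lambda)/\QQ}(x\lambda^n)$ for $n\ge1$. This sequence decays, and one conjugate of $\lambda$ lies outside $\TT$. Hence the corresponding conjugate of $x$ vanishes, and $x=0$. A conjugate inside $\TT$ shows in the same way that $\xi_n=0$ for $n\le d-1$. This contradicts $\sum_k\Phi_k\xi_k=1$.

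Thus $\chi$ takes a value of infinite order. Its kernel cannot span $\QQ(\lambda)$, for otherwise every element of $R$ would have a nonzero multiple in the kernel. The lemma follows, because multiplication by $y$ is a linear automorphism of $\QQ(\lambda)$.
\end{proof}

We shall use the theorem on unit equations in the following form \cite[Theorem 1.1]{ESS}. Let $H$ be a subgroup of $\CC^*$ of finite rank, that is, with $\dim_\QQ H\otimes\QQ<\infty$, and let $c_1,\dots,c_l\in\CC^*$. Then the equation $c_1z_1+\dots+c_lz_l=1$ has only finitely many solutions in $H^l$ for which no nonempty subsum of the left-hand side vanishes.

\begin{theorem}\label{main}
Let $\Gamma=K\rtimes_\alpha\ZZ$ be finitely generated and amenable. Let $\lambda$ be an algebraic number which has conjugates inside and outside $\TT$, and none on $\TT$. Suppose that there is a nonzero homomorphism $\iota:K\to(\CC,+)$ with $\iota\circ\alpha=\lambda\,\iota$.

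Then every step distribution on $\Gamma$ has an admissible character. Consequently, every Laplacian on $\Gamma$ is of holomorphic $\ell^p$-type for all $p\in[1,\infty)\setminus\{2\}$, and the conclusions of Corollary \ref{wave} hold.
\end{theorem}

\begin{proof}
Since $\Gamma$ is finitely generated, $\iota(K)$ is a finitely generated $R$-module. We compose $\iota$ with a suitable $\QQ(\lambda)$-linear map $\CC\to\QQ(\lambda)$ and clear denominators. In this way we may assume that $\iota$ is nonzero and takes values in $R$.

For $x\in R$ put $h_x(y)=\chi(x\,\iota(y))$. By \eqref{chi} this character is homoclinic, and $T^nh_x=h_{\lambda^nx}$. Collecting equal terms, we can write
$$
m_L(h_x)=\sum_{j}c_j\,\chi(xy_j),
$$
with finitely many distinct $y_j\in R$ and with $c_j>0$. Let $Z$ be the set of $x\in R$ for which this sum vanishes.

For $x\in Z$ choose a minimal vanishing subsum. It has at least two terms, and we divide it by one of them. The group $\chi(R)$ has finite rank, so the theorem on unit equations applies. It shows that, for some $j\ne j'$, the number $\chi(x(y_j-y_{j'}))$ belongs to a finite set which does not depend on $x$. By Lemma \ref{hyperplane}, $Z$ is contained in finitely many affine hyperplanes.

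Now consider the $M^d$ elements
$$
x=\sum_{k=0}^{d-1}x_k\lambda^k,\qquad x_k\in\{1,\dots,M\}.
$$
For these we have $|\chi(\lambda^nxy_j)-1|\le CMe^{-c|n|}$ with some $c>0$. Hence $\lambda^nx\notin Z$ whenever $|n|>C\log M$. So the $x$ for which $m_L(T^nh_x)$ vanishes for some $n$ lie in $O(\log M)$ hyperplanes. By Lemma \ref{hyperplane}, the $x$ for which $h_x$ is trivial lie in one further hyperplane.

Each hyperplane contains at most $M^{d-1}$ of our $M^d$ elements. For large $M$, some $h_x$ is therefore admissible, and Theorem \ref{criterion} applies.
\end{proof}

\begin{corollary}\label{lattices}
The conclusions of Theorem \ref{main} hold for every step distribution on each of the following groups:
\begin{itemize}
\item[(i)] $\ZZ^d\rtimes_A\ZZ$, where $A\in GL_d(\ZZ)$ has no eigenvalue on $\TT$, and in particular every lattice in the connected Lie group $\Sol$;
\item[(ii)] every finitely generated amenable group which maps onto a group as in {\rm(i)};
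\item[(iii)] the groups $\ZZ\wr\ZZ^r$, $r\ge1$, and the finitely generated nonabelian free solvable groups.
\end{itemize}
\end{corollary}

\begin{proof}
In case (i), let $\lambda$ be an eigenvalue of $A$ and let $\iota$ be a corresponding left eigenvector. The conjugates of $\lambda$ are eigenvalues of $A$, and their product is $\pm1$. So they lie on both sides of $\TT$. Every lattice in $\Sol$ is of this form with $d=2$.

In case (ii) we compose $\iota$ with the quotient map. The groups in (iii) map onto $\ZZ\wr\ZZ=\ZZ[x,x^{-1}]\rtimes\ZZ$. This group maps onto $\ZZ[\lambda]\rtimes\ZZ$ with $\lambda=(1+\sqrt5)/2$, which is a group as in (i).
\end{proof}

\section{Baumslag--Solitar and lamplighter groups}\label{examples}

Let $q\ge2$ be an integer. The group $BS(1,q)$ is $\ZZ[1/q]\rtimes\ZZ$, where $\alpha$ is multiplication by $q$. The lamplighter group $\ZZ_q\wr\ZZ$ is $\big(\bigoplus_{j\in\ZZ}\ZZ_q\,\epsilon_j\big)\rtimes\ZZ$, where $\alpha(\epsilon_j)=\epsilon_{j+1}$. Their standard generators are $(0,1)$ together with $(1,0)$ and $(\epsilon_0,0)$, respectively.

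\begin{corollary}\label{generic}
Let $\Gamma$ be $BS(1,q)$ or $\ZZ_q\wr\ZZ$. The conclusions of Theorem \ref{criterion} and Corollary \ref{wave} hold
\begin{itemize}
\item[(i)] whenever the support of $\mu$ contains only one element of the form $(y,L)$, and in particular for the standard generators;
\item[(ii)] for Lebesgue almost every step distribution with any prescribed support.
\end{itemize}
\end{corollary}

\begin{proof}
Both groups have a nontrivial homoclinic character $h$. For $BS(1,q)$ we take \eqref{chi} with $\lambda=q$, where $\xi_0=-1/q$. For $\ZZ_q\wr\ZZ$ we take a nontrivial character which depends only on the coefficient of $\epsilon_0$.

In case (i) we have $|m_L|\equiv\pi_L$, so $h$ is admissible. For (ii), note that for each $n$ the number $m_L(T^nh)$ is a nonzero linear function of the weights. It therefore vanishes only on a null set.
\end{proof}

The exceptional set in (ii) can be nonempty. Consider on $\ZZ_q\wr\ZZ$ the generating set
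$$
\mathcal S=\{(k\epsilon_0,1)^{\pm1}:k\in\ZZ_q\},
$$
whose Cayley graph is the Diestel--Leader graph $DL(q,q)$. The decomposition by the range of the walk, which we use below, is the one behind the description of the $\ell^2$-spectral measure in \cite{LNW}.

\begin{theorem}\label{lamp}
Let $\mu$ be a step distribution on $\ZZ_q\wr\ZZ$ supported in $\mathcal S$.
\begin{itemize}
\item[(i)] If $\mu$ is not uniform on $\mathcal S$, then $\cL$ is of holomorphic $\ell^p$-type for every $p\ne2$.
\item[(ii)] If $\mu$ is uniform on $\mathcal S$, then $\|F(P)\|_{p\to p}\le C\|F\|_{C^3[-1,1]}$ and $\sigma_p(P)=[-1,1]$ for all $p\in[1,\infty)$.
\end{itemize}
\end{theorem}

\begin{proof}
In case (i), the function $k\mapsto\mu(k\epsilon_0,1)$ on $\ZZ_q$ has a nonzero Fourier coefficient at some nontrivial character. Applying this character to the coefficient of $\epsilon_0$ gives an admissible $h$.

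In case (ii), the height of the walk performs a simple random walk on $\ZZ$. Each crossing of the edge $\{j,j+1\}$ adds a uniformly distributed multiple of $\epsilon_j$. Suppose that the height has range $[r,s]$. Given the path of the height, the $K$-component then has the uniform law $u_{r,s}$ on $\bigoplus_{r\le j<s}\ZZ_q\epsilon_j$.

Let $P_{r,s}$ be the compression of $P_0$ to $\ell^2([r,s])$. For a polynomial $F$ of degree at most $l$, put $F_{r,s}(n)=F(P_{r,s})(0,n)$ if $0,n\in[r,s]$, and $F_{r,s}(n)=0$ otherwise. By inclusion and exclusion, applied first to monomials $F$,
$$
F(P)\big(e,(x,n)\big)=\sum_{-l\le r\le0\le s\le l}\big(F_{r,s}-F_{r+1,s}-F_{r,s-1}+F_{r+1,s-1}\big)(n)\;u_{r,s}(x).
$$
The spectral theorem and the Cauchy--Schwarz inequality give $\|F_{r,s}\|_1\le(2l+1)^{1/2}\sup_{[-1,1]}|F|$. Hence
$$
\|F(P)\|_{p\to p}\le C\,(1+l)^{5/2}\sup_{[-1,1]}|F| .
$$
By Jackson's theorem, a function $F\in C^3$ is a sum of polynomials of degree at most $2^j$ and of size $O(2^{-3j}\|F\|_{C^3})$, $j\ge0$. Summing over $j$ proves the multiplier estimate.

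Applying this estimate to $(x-z)^{-1}$, we get $\sigma_p(P)\subset[-1,1]$. Conversely, $[-1,1]=a(\TT)\subset\sigma_2(P)$, and $\sigma_2(P)\subset\sigma_p(P)$ by duality and interpolation.
\end{proof}

\begin{remark}
Corollary \ref{generic} and Theorem \ref{lamp} exhibit two Cayley graphs of the same group with opposite behaviour. For $p\ne2$, the norm of $\cos(t\sqrt{\cL})$ on $\ell^p$ grows exponentially on the first and at most polynomially on the second. In particular, the type of the Laplacian and the $p$-independence of its spectrum are not quasi-isometry invariants of Cayley graphs.
\end{remark}

\begin{remark}\label{open}
We do not know whether every Laplacian on $BS(1,q)$ is of holomorphic type. Consider the uniform measure on $(0,1)^{\pm1}$ and $(1,1)^{\pm1}$ in $BS(1,2)$. Here $m_1(T^nh)=(1+h(2^n))/4$, and every nontrivial homoclinic $h$ takes the value $-1$ at some $2^n$. So Theorem \ref{criterion} does not apply.

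Nor does our proof cover all virtually polycyclic groups of exponential growth. It leaves open the groups $\ZZ^d\rtimes_A\ZZ$ for which the characteristic polynomial of $A$ is irreducible and has some, but not all, roots on $\TT$. It also leaves open irreducible extensions by $\ZZ^r$ with $r\ge2$, and general finite extensions of the groups in Corollary \ref{lattices}.
\end{remark}

\end{document}
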